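\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Sbar}{\overline{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\hh}{\widehat{h}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

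\title[Curves in the universal abelian surface]{The Zilber--Pink conjecture for curves in the universal abelian surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cA\to S$ be a family of abelian surfaces over a curve and let $P$ be a section that lies in no proper algebraic subgroup of the geometric generic fiber, everything being defined over $\Qbar$. We show that there are only finitely many $s$ such that $\cA_s$ has extra endomorphisms and $P(s)$ lies in a proper algebraic subgroup of $\cA_s$. No hypothesis on the degenerations of the family is needed. In particular, a non-torsion section of a simple family generates a Zariski dense subgroup of all but finitely many fibers. Together with the known results on torsion points and on the moduli space, this gives the Zilber--Pink conjecture for every curve over $\Qbar$ in the universal abelian surface.
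\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth irreducible curve and let $\cA\to S$ be an abelian scheme of relative dimension $2$, both defined over $\Qbar$. An irreducible curve $\cC\subseteq\cA$ over $\Qbar$ which dominates $S$ defines a point $P$ of the geometric generic fiber $\cA_{\overline\eta}$. We say that $\cC$ is \emph{generating} if $P$ lies in no proper algebraic subgroup of $\cA_{\overline\eta}$. We call a fiber $\cA_s$ \emph{exceptional} if the specialization map
$$
\End(\cA_{\overline\eta})\otimes\Q\longrightarrow\End(\cA_s)\otimes\Q
$$
is not surjective. An endomorphism outside its image is called \emph{non-generic}.

Masser and Zannier \cite{MZ12,MZ14,MZ15} proved that a generating curve contains only finitely many torsion points. According to the Zilber--Pink conjecture \cite{Pink}, on an exceptional fiber it should already be unlikely for the point to fall into a subgroup of dimension one. We prove that this is so.

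\begin{theorem}\label{main}
Let $\cC\subseteq\cA$ be a generating curve. Then only finitely many points of $\cC$ lie in a proper algebraic subgroup of an exceptional fiber.
\end{theorem}

If $\cA$ is the square of an elliptic family, the exceptional fibers are those with complex multiplication, and the theorem is due to Barroero \cite{Bar}, who treats all fibered powers. Ferrigno extended Barroero's result to the CM fibers of arbitrary abelian schemes \cite{FerCM}. He also dealt with isogenies between two elliptic families under an asymmetry hypothesis \cite{FerIso}.

When $\cA_{\overline\eta}$ is simple there are in general infinitely many non-simple fibers, and most of them do not have complex multiplication. Every non-simple fiber is then exceptional, so we obtain the following strengthening of \cite{MZ15}.

\begin{corollary}\label{simple}
Suppose that $\cA_{\overline\eta}$ is simple and that $P$ is a non-torsion section defined over $\Qbar$. Then $\Z P(s)$ is Zariski dense in $\cA_s$ for all but finitely many $s\in S(\C)$.
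\end{corollary}

As an example take the curves $y^2=x^6+x+t$, with their two points at infinity $\infty_\pm$. The generic Jacobian is simple and $\infty_+-\infty_-$ is not torsion on it \cite{MZ15}. So there are only finitely many $t\in\C$ for which the curve has a non-constant map to an elliptic curve that identifies $\infty_+$ and $\infty_-$.

Let $\pi:\mathfrak A_2\to\mathbb A_2$ be the universal principally polarized abelian surface with a full level structure of level at least $3$. It is a mixed Shimura variety of dimension five. We write $\langle X\rangle$ for the smallest special subvariety containing an irreducible subvariety $X$.

\begin{theorem}\label{ZP}
Let $\cC\subseteq\mathfrak A_2$ be an irreducible curve defined over $\Qbar$. Then only finitely many points of $\cC$ lie in special subvarieties of codimension at least $2$ in $\langle\cC\rangle$.
\end{theorem}

This statement contains the Zilber--Pink conjecture for curves in $\mathbb A_2$. After work of Daw and Orr \cite{DO}, that case was settled in the recent preprint \cite{OAI} and its companions. We use it as an input for Theorem \ref{ZP}. Theorem \ref{main} and Corollary \ref{simple} do not depend on it.

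We follow the strategy of Pila and Zannier \cite{PZ}, with the counting step arranged as in \cite{Bar}. The difficulty is the lower bound for Galois orbits. Suppose that a multiple of $P(s)$ lies on an elliptic curve $E\subseteq\cA_s$ of degree $n$. We must bound $n$ by a power of the degree $D$ of $s$. Class numbers are of no help, as the fiber need not be CM. The bounded height theorems used for flat subgroup schemes \cite{Sil83,BC,BCGT} do not apply, as $E$ does not extend to the family. The height bounds of \cite{DO,OAI,Papas} concern points satisfying two conditions in the moduli space, and we have only one. We use two arguments, depending on how the family degenerates.

If all simple factors of the family degenerate at a common point $c$, we apply Runge's method on the torsion covers of $S$. Each place $v$ at which $s$ is close to $c$ singles out a toric subgroup of $\cA_s[p]$, and we ask whether this subgroup is compatible with the splitting given by $E$. If $s$ has large height, the answers for different small primes $p$ are almost independent as $v$ varies. But the answer is always yes, except at $O(D)$ places, and so few places cannot carry many independent events. This bounds the height of $s$ by a power of $D$. The tool is a uniform version of the decomposition theorem of Weil and Bombieri \cite{Bom}. Runge's method was applied to modular curves of growing level by Bilu and Parent \cite{BiluParent}.

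If there is no such point, then, apart from some easy cases, $E$ has potentially good reduction outside a fixed set of primes. Lang's conjectural lower bound for the N\'eron--Tate height is known for such curves, by ideas of Silverman \cite{Sil81}, Hindry and Silverman \cite{HS}, David \cite{David} and Petsche \cite{Pet}. Positivity of the Hodge bundle shows that the height of $E$ is essentially as large as that of $s$. On the other hand, measuring our point on $E$ instead of $\cA_s$ divides its height by $n$. Comparing the two bounds $n$.

The second argument needs the subgroup to be an elliptic curve. For this reason we do not obtain the conjecture for fibered powers of $\mathfrak A_2$, or in higher relative dimension.

The constants implied by $\ll$ and $O(\cdot)$ depend only on $\cA$, $\cC$ and the fixed choices attached to them, unless a subscript indicates otherwise.

\section{Proof of Theorem \ref{ZP}}

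We deduce Theorem \ref{ZP} from Theorem \ref{main} and the following two results.
\begin{enumerate}
\item[(T)] A generating curve in an abelian surface scheme contains only finitely many torsion points \cite{MZ12,MZ14,MZ15}; see also \cite[Theorem 1.1]{BC}. For a constant family this is Raynaud's theorem \cite{Ray}.
\item[(M)] An irreducible curve $X\subseteq\mathbb A_2$ over $\Qbar$ contains only finitely many points $s$ with $\dim\langle s\rangle\le\dim\langle X\rangle-2$. This is \cite[Theorem 1.3]{OAI} if $\langle X\rangle=\mathbb A_2$. Otherwise it is a case of the Andr\'e--Oort conjecture \cite{PT}.
\end{enumerate}

The special subvarieties of $\mathfrak A_2$ are, up to finite covers, the torsion translates of abelian subschemes over special subvarieties of $\mathbb A_2$; see \cite[Proposition 1.1]{GaoAPZ}. Every abelian subvariety of the fiber over $s$ extends over a finite cover of $\langle s\rangle$. Hence, for $x\in\mathfrak A_2(\C)$,
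$$
\dim\langle x\rangle=a(x)+b(x),\qquad\text{where } a(x)=\dim\langle\pi(x)\rangle,\quad b(x)=\dim\overline{\Z x}.
$$
Let $a$ and $b$ be the values at a very general point of $\cC$. Then $\dim\langle\cC\rangle=a+b$, and $a(x)\le a$, $b(x)\le b$ for all $x\in\cC$. We must show that $a(x)+b(x)\le a+b-2$ holds only finitely often.

Pull back the universal family to the normalization of $\cC$, and let $P$ be the tautological section. The points with $a(x)\le a-2$ are finite in number by (M); there are none if $\pi(\cC)$ is a point. The points with $b(x)\le b-2$ are finite in number by (T).

There remain the points with $a(x)<a$ and $b(x)<b$. The Hodge group of an abelian surface is the connected centralizer of its endomorphisms in $\Sp_4$ \cite{MoZa}. So $a(x)<a$ implies that the fiber is exceptional. If $b=2$ we conclude by Theorem \ref{main}.

If $b=1$, then after a finite cover and an isogeny the family is $\cE_1\times\cE_2$ and $P=(P_1,0)$. The section $P_1$ is not torsion, but it becomes torsion at the points in question. The geometric generic fiber of $\cE_2$ has infinite rank, so over a further cover there is a section $P_2$ such that $(P_1,P_2)$ is generating. Theorem \ref{main}, applied to $(P_1,P_2)$, completes the proof. \qed

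\section{Preliminaries}

The rest of the paper is devoted to Theorem \ref{main}.

\subsection{The family}

An isotrivial family has no exceptional fibers, so we assume that $\cA$ is not isotrivial. The theorem is unaffected by finite covers of $S$, by isogenies, and by adding or removing finitely many fibers. We may therefore assume the following.

The curve $\cC$ is the image of a section $P$. The scheme $\cA$ has a principal polarization $L$ and a level $3$ structure. All endomorphisms of $\cA_{\overline\eta}$ are defined over $S$, and the Zariski closure $G$ of the monodromy group $\Gamma\subseteq\Sp_4(\Z)$ is connected. All these data are defined over a number field $k\subseteq\C$. By Gabber's lemma \cite{Del}, we may also assume that $\cA$ extends to a semiabelian scheme $\cG$ over a projective $\mathcal O_k$-model of the smooth completion $\Sbar$. We take $S$ to be the whole open subset of $\Sbar$ over which $\cG$ is abelian. The points of $\Sbar\setminus S$ are called \emph{cusps}, and we assume that they are $k$-rational.

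Finally, we may assume that the family is of one of three types.
\begin{enumerate}
\item[(I)] $\cA_{\overline\eta}$ is simple.
\item[(II)] $\cA=\cE_1\times\cE_2$, where $\cE_1$ and $\cE_2$ are non-isotrivial and not isogenous.
\item[(III)] $\cA=\cE_1\times\cE_2$, where $\cE_1$ is non-isotrivial and $\cE_2$ is constant or equal to $\cE_1$.
\end{enumerate}
In the last two cases $L$ is the product polarization.

In type (I) the generic endomorphism algebra is $\Q$, a real quadratic field $F$ or an indefinite quaternion division algebra $B$. The group $G$ is a non-trivial normal subgroup of the derived generic Mumford--Tate group \cite[Theorem 1]{Andre}. It is therefore $\Sp_4$, $\mathrm{Res}_{F/\Q}\SL_2$ or $\SL_1(B)$ respectively. In the quaternionic case there are no cusps, because $B$ cannot act on a non-zero rational vector space of dimension at most $2$. In type (II) we have $G=\SL_2\times\SL_2$.

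By a \emph{common cusp} we mean any cusp in type (I), and a cusp at which both factors degenerate in type (II).

For an endomorphism $u$ of $\cA_s$, let $\|u\|$ be its operator norm for the Hermitian form of $L$. Its square is the largest eigenvalue of $u^\dagger u$, where $\dagger$ is the Rosati involution. In particular $\|u\|$ is invariant under Galois conjugation. The endomorphisms of bounded norm form a scheme which is finite over $S$, and its one-dimensional components come from $\End(\cA_{\overline\eta})$. Thus
\begin{equation}\label{finite}
\text{only finitely many fibers have a non-generic endomorphism of norm}\le T,
\end{equation}
for any given $T$. All exceptional fibers lie over algebraic points.

\subsection{Heights}

For a place $v$ of a number field $K$ we put $d_v=[K_v:\Q_v]/[K:\Q]$. The Weil height of $\alpha\in K$ is $h(\alpha)=\sum_v d_v\log^+|\alpha|_v$. We fix an ample height on $\Sbar$ with values at least $2$. For $s\in S(\Qbar)$ we denote its value by $h=h(s)$, and we put
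$$
K=k(s),\qquad D=D(s)=\max\{2,[K:\Q]\}.
$$
Because of the level structure, all endomorphisms and abelian subvarieties of $\cA_s$ are defined over $K$ \cite{Silverberg}.

We write $h_F$ for the stable Faltings height. It is bounded below in each dimension, it is additive on products, and it changes by at most $\frac12\log N$ under an isogeny of degree $N$ \cite{Fal}. For an elliptic curve $E$, the numbers $\max\{1,h_F(E)\}$ and $\max\{1,h(j_E)\}$ are comparable. Let $\hh_L$ be the N\'eron--Tate height attached to $L$. By \cite{Fal,Sil83},
\begin{equation}\label{heights}
h_F(\cA_s)\ll h,\qquad \hh_L(P(s))\ll h .
\end{equation}

Let $I(s)$ be the largest entry of $\mathrm{Im}\,\tau$, as $\tau$ runs over the Siegel reduced period matrices of the conjugates of $\cA_s$ over $k$. Masser's matrix lemma \cite{Masser} (see also \cite{Aut}) gives
\begin{equation}\label{matrix}
I(s)\ll Dh .
\end{equation}
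If there are no cusps, then $I(s)\ll1$ by compactness.

\subsection{Points on elliptic curves}

On an elliptic curve we use the N\'eron--Tate height $\hh$ attached to the divisor $(O)$. The following lemma is essentially known \cite{David,Pet}. We prove it in the form that we need.

\begin{lemma}\label{lang}
Let $E$ be an elliptic curve over a number field $K$ of degree at most $D$, and let $R\in E(K)$. The following hold with absolute implied constants.
\begin{enumerate}
\item Put $H=\max\{2,h(j_E)\}$. Either $R$ is torsion of order $\ll(DH)^2$, or $\hh(R)\gg(DH)^{-6}$.
\item Let $\nu\ge2$ be an integer such that $|j_E|_v>1$ for at most $\nu$ places $v$ of $K$. Either $R$ is torsion of order $\ll\nu$, or $h(j_E)\ll\nu^3\hh(R)+\log\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $J_v=\log^+|j_E|_v$. Let $\epsilon_v=1$ for archimedean $v$ and $\epsilon_v=0$ otherwise. Away from $O$ we have $\hh=\sum d_v\lambda_v$, where $\lambda_v$ are the N\'eron functions of \cite[Chapter VI]{SilAT}. For distinct points $R_1,\dots,R_N$,
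\begin{equation}\label{elkies}
\sum_{i\ne l}\lambda_v(R_i-R_l)\ge-\frac{N}{12}J_v-\epsilon_vN(\log N+O(1)).
\end{equation}
For archimedean $v$ this is Elkies's inequality; see \cite{BakerPetsche}. For finite $v$ with $J_v=0$ we have $\lambda_v\ge0$. For finite $v$ with $J_v>0$, the Tate uniformization gives a homomorphism $\beta:E(\overline K_v)\to\R/\Z$ with $\lambda_v\ge\frac12B_2(\beta)J_v$, where $B_2$ is the periodic Bernoulli function. Its Fourier coefficients are non-negative and $B_2(0)=1/6$, so \eqref{elkies} follows.

We claim that, for an absolute constant $\kappa$ and every $v$, the group $E(\overline K_v)$ is a union of $\kappa$ subsets such that
\begin{equation}\label{box}
\lambda_v(R'-R'')\ge J_v/48+\epsilon_v
\end{equation}
for distinct $R',R''$ in the same subset. For finite $v$ this follows from $B_2(\beta)\ge1/12$ for $|\beta|\le1/12$. For archimedean $v$, write the points as $\alpha+\beta\tau$ with $\tau$ reduced and $\alpha,\beta\in\R/\Z$. The $q$-expansion of $\lambda_v$ gives $\lambda_v\ge J_v/24-O(1)$ for $|\beta|\le1/12$, which is enough when $J_v$ is large. When $J_v$ is bounded, $\tau$ lies in a compact set, and $\lambda_v\to\infty$ uniformly as $(\alpha,\beta)\to0$. This proves the claim.

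Let $N\ge2$, and suppose that the order of $R$ is at least $\kappa N$, possibly infinite. Choose a place $v$. Among the first $\kappa N$ multiples of $R$ there are $N$ in the same subset. We sum the heights of their differences, using \eqref{box} at $v$ and \eqref{elkies} elsewhere. After dividing by $N$ we get
$$
\kappa^2N^3\,\hh(R)\ge(N-1)\,d_v\left(\frac{J_v}{48}+\epsilon_v\right)-\frac{h(j_E)}{12}-\log N-O(1).
$$
For (1), take $v$ archimedean and $N$ a large multiple of $(DH)^2$. The right-hand side is then at least $1$. For (2), take $v$ with $d_vJ_v\ge h(j_E)/\nu$ and $N=8\nu+1$. The right-hand side is then at least $h(j_E)/12-O(\log\nu)$.
\end{proof}

\subsection{The size of a relation}\label{size}

Let $\Xi$ be the set of $s\in S(\Qbar)$ such that $\cA_s$ is exceptional and $P(s)$ is a non-torsion point of a proper algebraic subgroup. By (T), it is enough to prove that $\Xi$ is finite.

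For $s\in\Xi$, the identity component $E$ of $\overline{\Z P(s)}$ is an elliptic curve. Put $n=L\cdot E$, and let $m$ be the order of $P(s)$ in $\cA_s/E$. Let $E'\subseteq\cA_s$ be the complementary elliptic curve. Since $L$ is principal, we have $L\cdot E'=n$ and $\cA_s/E\cong E'$, and the sum $E\times E'\to\cA_s$ has degree $n^2$ \cite[Section 12.1]{BL}. There is an endomorphism $\rho$ of $\cA_s$ which is $0$ on $E$ and $n$ on $E'$. Thus $\varphi=m\rho$ satisfies
$$
\varphi(P(s))=0,\qquad\|\varphi\|=mn .
$$
The restriction of $\hh_L$ to $E$ is $n\hh$. By \eqref{heights}, the point $mP(s)\in E(K)$ therefore has
\begin{equation}\label{small}
\hh(mP(s))\ll m^2h/n .
\end{equation}
Let $u$ be a non-generic endomorphism of $\cA_s$ of least norm.

\begin{lemma}\label{rel}
For $s\in\Xi$ we have $\max\{mn,\|u\|\}\ll(Dh)^{O(1)}$.
\end{lemma}

\begin{proof}
By \eqref{heights} and the properties of $h_F$, the heights $h(j_E)$ and $h(j_{E'})$ are $\ll h+\log n$. Lemma \ref{lang}(1), applied on $\cA_s/E$, gives $m\ll D^2(h+\log n)^2$. Applied on $E$, together with \eqref{small}, it gives $n\ll m^2hD^6(h+\log n)^6$. These inequalities bound $m$ and $n$.

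In type (I) the generic endomorphism algebra is a division algebra. So $\rho$ is non-generic and $\|u\|\le n$.

In the other types there are two ways for a fiber to be exceptional. A non-isotrivial factor may acquire complex multiplication. Its discriminant then has absolute value $\ll D^3$ by Siegel's theorem, and this bounds $\|u\|$. Or the two factors may become isogenous without being so generically. Then there is an isogeny of degree $\ll(Dh)^{O(1)}$, by the estimate of Masser and W\"ustholz in the form \cite[Th\'eor\`eme 1.4]{GR}.
\end{proof}

We define the \emph{complexity} of $s\in\Xi$ as
$$
\Delta(s)=\max\{mn,\|u\|,I(s)\}.
$$
By Lemma \ref{rel} and \eqref{matrix},
\begin{equation}\label{complexity}
\Delta(s)\ll(Dh)^{O(1)} .
\end{equation}

\subsection{Uniformisation}

Let $\widetilde S$ be the universal cover of $S(\C)$. A flat symplectic basis of the homology gives a holomorphic period matrix $\tau$ on $\widetilde S$. Put $\Pi=(\tau\ \ 1_2)$, so that the fibers are $\C^2/\Pi\Z^4$. A logarithm of $P$ is a holomorphic map $z=\Pi b$, where $b$ takes values in $\R^4$. A real $4\times4$ matrix $g$ commutes with the complex structure of the fiber exactly when
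\begin{equation}\label{hodge}
\Pi\,g\begin{pmatrix}1_2\\-\tau\end{pmatrix}=0 .
\end{equation}
In that case it acts on $\C^2$ by the matrix $g_\tau=\Pi g\binom{0}{1_2}$.

We put $\cB=\cA$, except when $\cE_2$ and the second coordinate of $P$ are both constant, in which case we put $\cB=\cE_1\times0$. Thus $\cB$ is the smallest abelian subscheme that contains $P$ up to torsion sections and constant sections. Let $V_\cB\subseteq\R^4$ be its real homology. The map $b$ is constant modulo $V_\cB$. So $z$ lies in an affine subspace of direction $\Lie\cB$ which is defined over $\C(\tau)$.

The functional transcendence statement that we need is
\begin{equation}\label{ax}
\trdeg_{\C(\tau)}\C(\tau,z)=\dim\cB_s .
\end{equation}
It goes back to Andr\'e \cite{Andre}. In this generality it follows from two results of Gao. The Zariski closure of the image of $(\tau,z)$ is weakly special \cite[Theorem 8.1]{GaoAO}. A weakly special subvariety is a translate of an abelian subscheme by a torsion section and a constant section \cite[Proposition 1.1]{GaoAPZ}.

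\section{O-minimality and the counting estimate}

Definable will mean definable in $\R_{\mathrm{an,exp}}$. We use the following result of Habegger and Pila.

\begin{proposition}[{\cite[Corollary 7.2]{HP}}]\label{HP}
Let $Z\subseteq\R^{l}\times\R^{l'}$ be definable and let $\epsilon>0$. There is a constant $c$ with the following property. Suppose that, for some $T\ge1$, the points of $Z$ whose first component is rational of height at most $T$ have more than $cT^\epsilon$ distinct second components. Then $Z$ contains a continuous definable arc whose first component is semialgebraic and whose second component is not constant.
\end{proposition}

\begin{proposition}\label{count}
For every $\epsilon>0$ and $s\in\Xi$ we have $D(s)\ll_\epsilon\Delta(s)^\epsilon$.
\end{proposition}

\begin{proof}
By the theorem of Peterzil and Starchenko \cite{PS} and cell decomposition, $S(\C)$ is a finite union of definable cells $U$ with the following property. For a suitable lift of $U$ to $\widetilde S$, and a suitable basis and logarithm, the maps $\tau$ and $b$ are definable on $U$. Moreover $b(U)\subseteq[0,1]^4$, and $\tau(U)$ lies in finitely many translates of Siegel's fundamental domain.

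Fix such a cell. Let $\mathcal R$ be the space of real matrices that satisfy \eqref{hodge} on all of $\widetilde S$. A rational element of $\mathcal R$ acts on a very general fiber, so it belongs to $\End(\cA_{\overline\eta})\otimes\Q$. Let $Z$ be the definable set of
$$
(g,f,\mu;\sigma)\in M_4(\R)\times M_4(\R)\times\R^4\times U
$$
such that $g$ and $f$ satisfy \eqref{hodge} at $\sigma$, and
$$
g\notin\mathcal R,\qquad fV_\cB\ne0,\qquad f\,b(\sigma)=\mu .
$$

We claim that $Z$ contains no arc along which $(g,f,\mu)$ is semialgebraic and $\sigma$ is not constant. Suppose that there is one. After shrinking it, we may assume that it is real analytic, and we view all coordinates as functions on it. The field $\mathcal K=\C(g,f,\mu)$ has transcendence degree at most $1$ over $\C$.

Let $\mathcal T$ be the Zariski closure of $\tau(\widetilde S)$. An algebraic relation among $\tau$ and $z$ along the arc holds on all of $\widetilde S$, by the identity theorem. So \eqref{ax} gives, along the arc,
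$$
\trdeg_\C\C(\tau,z)=\dim\mathcal T+\dim\cB_s .
$$
Since $g\notin\mathcal R$, equation \eqref{hodge} cuts out a proper subvariety of $\mathcal T$ over $\mathcal K$. Hence $\trdeg_{\mathcal K}\mathcal K(\tau)\le\dim\mathcal T-1$. We also have the linear equation $f_\tau z=\Pi\mu$, and $f_\tau$ does not vanish on $\Lie\cB$. Hence $\trdeg_{\mathcal K(\tau)}\mathcal K(\tau,z)\le\dim\cB_s-1$. Adding up, we find
$$
\trdeg_\C\C(\tau,z)\le\dim\mathcal T+\dim\cB_s-1 .
$$
This contradiction proves the claim.

Now let $s\in\Xi$. Some cell $U$ contains $\gg D$ conjugates $\sigma$ of $s$ over $k$. For each of them, let $g$ and $f$ be the integer matrices of the corresponding conjugates of $u$ and $\varphi$. Then $g\notin\mathcal R$ and $\mu=f\,b(\sigma)\in\Z^4$. We also have $fV_\cB\ne0$. This is clear if $\cB=\cA$, and otherwise $fV_\cB=0$ would make the constant coordinate of $P$ a torsion point. So $(g,f,\mu;\sigma)\in Z$.

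For a reduced period matrix, the norm on $\R^4$ given by $L$ and the Euclidean norm differ by a factor $O(I(s)^{1/2})$. The entries of $g$, $f$ and $\mu$ are therefore $\ll\Delta(s)^2$. Proposition \ref{HP} and the claim give the result.
\end{proof}

\section{Families with a common cusp}

In this section, sums over $w$ run over the places of a sufficiently large finite Galois extension of $k$.

\subsection{Runge's method}

We need the decomposition theorem of \cite{Bom} with polynomial dependence on the curve.

\begin{lemma}\label{runge}
Let $\Phi\in k[x,y]$ be monic and separable in $y$, with degree and logarithmic height at most $\Lambda\ge2$. Let $\cY$ be the smooth projective curve over $\Qbar$, possibly disconnected, defined by $\Phi=0$. For a pole $\fc$ of $x$ on $\cY$, let $e_\fc$ be its order. There are numbers $R_v\ge1$, indexed by the places of $k$, with $\sum d_v\log R_v\ll\Lambda^{O(1)}$ and with the following properties.
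\begin{enumerate}
\item For $w\mid v$, the $w$-adic set $\{|x|_w>R_v\}\subseteq\cY$ is a disjoint union of discs $\mathbb D_w(\fc)$, one around each pole. On $\mathbb D_w(\fc)$ the function $1/x$ is the $e_\fc$-th power of a coordinate.
\item Let $Q\in\cY(\Qbar)$ be a point with $\xi=x(Q)\ne\infty$. Let $\fc$ be a pole on the same component, and let $\delta$ be the degree of $x$ on that component. Then, for $0<\epsilon<1$,
$$
\Bigl|\sum_{w:\,Q\in\mathbb D_w(\fc)}d_w\log|\xi|_w-\frac{e_\fc}{\delta}h(\xi)\Bigr|\le\epsilon h(\xi)+O\bigl((\Lambda/\epsilon)^{O(1)}\bigr).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
At a pole $\fc$ put $e=e_\fc\le\Lambda$, and use the parameter $t=x^{-1/e}$. Then $y=t^{-e\Lambda}\sum_{j\ge0}a_jt^j$, where we have taken $\Lambda$ to be an integer. The quantitative form of Eisenstein's theorem \cite{DvdP,BB} gives numbers $B_v\ge1$ with $\sum d_v\log B_v\ll\Lambda^{O(1)}$ and $|a_j|_w\le B_v^{j+1}$, for all $\fc$, $j$ and $w\mid v$.

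Let $R_v$ be the maximum of $B_v^\Lambda$, or of $(2B_v)^\Lambda$ if $v$ is archimedean, and of the absolute values of the roots of the discriminant of $\Phi$. For $|x|_w>R_v$ the series converge and give all the roots of $\Phi(x,\cdot)$, which are distinct. This proves (1).

For (2), denote the sum by $S_\fc$ and let $a=\lceil\Lambda^2/\epsilon\rceil$. Consider functions
$$
f=\sum_{i\le a,\ j<\delta}c_{ij}x^iy^j
$$
on the component of $Q$. The monomials are linearly independent there, and there are $(a+1)\delta$ of them. The function $t^{e(a+\Lambda^2)}f$ is regular at $\fc$. By Cramer's rule we can choose $f\ne0$, with coefficients of height $\ll(a\Lambda)^{O(1)}$, such that this function vanishes at $\fc$ to order at least $a\delta$.

Suppose first that $f(Q)=0$. Then $\xi$ is a root of the resultant of $f$ and the relevant irreducible factor of $\Phi$. This resultant is not zero, so $h(\xi)\ll(a\Lambda)^{O(1)}$ and (2) is trivial.

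Otherwise we estimate $f(Q)$ at each place. Since $\Phi$ is monic, we have at every $w$
$$
\log|f(Q)|_w\le(a+\Lambda^2)\log^+|\xi|_w+\eta_w,\qquad\text{where }\sum_wd_w\eta_w\ll(a\Lambda)^{O(1)} .
$$
If $Q\in\mathbb D_w(\fc)$, we apply the Schwarz lemma to $t^{e(a+\Lambda^2)}f$ on that disc. It allows us to subtract $(a\delta/e)\log|\xi|_w$ from the right-hand side, with errors $\eta_w$ of the same total size. The product formula now gives
$$
S_\fc\le\frac{e_\fc}{\delta}(1+\epsilon)h(\xi)+O\bigl((a\Lambda)^{O(1)}\bigr).
$$
This holds for every pole on the component. We have $\sum e_\fc=\delta$, and $\sum S_\fc\ge h(\xi)-\sum d_v\log R_v$ by (1). So the upper bounds for the other poles give the lower bound for $S_\fc$.
\end{proof}

\subsection{Torsion covers}

Let $c$ be a common cusp. We fix $x\in k(S)$ with a simple pole at $c$, and put $t=1/x$. For $M\ge1$, let $\cY_M\to\Sbar$ be the smooth completion of the cover that parametrizes the isomorphisms $(\Z/M)^4\to\cA_s[M]$.

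\begin{lemma}\label{cover}
The curve $\cY_M$, with the function $x$, is defined by a polynomial as in Lemma \ref{runge}, with $\Lambda\ll M^{O(1)}$.
\end{lemma}

\begin{proof}
The degree $\delta$ of $x$ on $\cY_M$ is $\ll M^{16}$. Fix a symmetric projective embedding of $\cA$ over an open subset of $S$. The Weil and N\'eron--Tate heights differ by $O(h(s))$ \cite{Sil83}, so the torsion points of $\cA_s$ have height $\ll h(s)$.

Choose a ratio $\psi$ of two linear forms which is finite and injective on the generic $M$-torsion. Let $y_0$ be a linear combination of a fixed generator of $k(S)$ over $k(x)$ and of the values of $\psi$ at the four basis points. All the coefficients can be taken to be integers $\ll M^{O(1)}$, and such that $y_0$ separates the generic fiber of $x$.

Let $\sum_{j\le\delta}a_j(x)y^j$ be the characteristic polynomial of $y_0$, scaled so that the $a_j\in k[x]$ are coprime. For all but finitely many $\xi\in\Qbar$, its roots at $x=\xi$ have height $\ll h(\xi)+\log 2M$. Hence
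$$
h\bigl(a_0(\xi):\dots:a_\delta(\xi)\bigr)\ll\delta\,(h(\xi)+\log2M).
$$
Letting $h(\xi)\to\infty$ shows that $\delta'=\max\deg a_j\ll\delta$. Among tuples of degree at most $\delta'$, the tuple $(a_j)$ is determined up to a scalar by its projective values at $2\delta'+1$ points. These are linear conditions, and we can take the points to be roots of unity. By Cramer's rule the tuple has height $\ll M^{O(1)}$. The function $y=a_\delta(x)y_0$ satisfies a monic equation of the required size.
\end{proof}

Let $T$ be the toric part of $\cG_c$. By the rigidity of groups of multiplicative type, $T[M]$ lifts uniquely to a subgroup $T_M$ of $\cG$ over $k[[t]]$; see \cite[Chapter II]{FC}. Its generic fiber is isotropic for the Weil pairing and stable under $\End(\cA)$. At a point $\fc$ of $\cY_M$ above $c$, the level structure identifies it with a subgroup $W(\fc)\subseteq(\Z/M)^4$.

Let $s\in S(\Qbar)$, and let $Q:(\Z/M)^4\to\cA_s[M]$ be a point of $\cY_M$ above $s$. If $Q\in\mathbb D_w(\fc)$ with $\fc$ above $c$, we put
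$$
W_{M,w}=Q(W(\fc))\subseteq\cA_s[M].
$$
Equivalently, $W_{M,w}$ is the fiber at $s$ of the unique analytic subgroup of $\cA[M]$, over the punctured $w$-adic disc around $c$, whose formal germ is $T_M$. This description shows that $W_{M,w}$ does not depend on $Q$, and that it is compatible with passing to divisors of $M$. It also shows that $W_{M,\sigma w}=\sigma W_{M,w}$ for $\sigma\in\mathrm{Gal}(\Qbar/K)$.

\begin{lemma}\label{stable}
There is a finite set $\Sigma$ of places of $k$, independent of $s$ and $M$, such that $W_{M,w}$ is stable under $\End(\cA_s)$ whenever it is defined and $w$ does not lie above $\Sigma$.
\end{lemma}

\begin{proof}
Choose $\Sigma$, containing the archimedean places, so that the following hold outside $\Sigma$. The model of $\Sbar$ is smooth, $t$ is a parameter along the section $c$, and the restriction of $\cG$ to this section is an extension of an abelian scheme by a torus.

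Let $v\notin\Sigma$ and $w\mid v$. The $w$-adic disc around $c$ lies in the residue disc of $c$. The $M$-torsion of the torus lifts to a subgroup of multiplicative type of $\cG$ over $\mathcal O_v[[t]]$. Its formal germ is $T_M$, so its fiber at $s$ is $W_{M,w}$. Thus $W_{M,w}$ is the unique lift of the $M$-torsion of the toric part of the reduction of $\cA_s$ at $w$. An endomorphism of $\cA_s$ extends to the semiabelian model and preserves this toric part. By uniqueness it preserves the lift.
\end{proof}

\subsection{The height bound}

\begin{proposition}\label{degenerate}
Suppose that there is a common cusp. Let $s\in\Xi$, and in type (II) assume that $E$ is not one of the two factors. Then $h\ll D^{O(1)}$.
\end{proposition}

\begin{proof}
We may assume that $x(s)\neq\infty$ and that $h$ is large, so that $h(x(s))$ and $h$ are comparable.

\emph{Choice of primes.} The group $G$ is simply connected. By strong approximation \cite{Nori}, there is $p_0\ge3$ such that $\Gamma$ maps onto $G(\mathbb F_p)\times G(\mathbb F_q)$ for all distinct primes $p,q>p_0$.

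If $G\ne\Sp_4$, we fix a non-scalar symmetric endomorphism $\iota$ of $\cA$ whose square is a positive integer $d$. In type (II) we take $\iota=(1,-1)$. The curve $E$ is not stable under $\iota$. Indeed, otherwise $d$ would be a square, so we would be in type (II) and $E$ would be a factor. Therefore
$$
E\times E\longrightarrow\cA_s,\qquad(e_1,e_2)\longmapsto e_1+\iota e_2,
$$
is an isogeny. Its degree $n'$ is at most $dn^2$, by Hadamard's inequality.

We call a prime $p>p_0$ \emph{good} if $p\nmid n$ and, when $G\ne\Sp_4$, if moreover $p\nmid n'$ and $d$ is a non-zero square modulo $p$. Let $r-2$ be the number of places of $K$ above $\Sigma$, so that $r\ll D$. By Lemma \ref{rel} we have $\log n\ll\log(Dh)$. Hence there is a set $\mathcal P$ of $r$ good primes, all of which are at most
$$
X\ll(D+\log h)^2 .
$$

\emph{Split subgroups.} Let $M$ be a prime in $\mathcal P$ or a product of two of them, and let $Q\in\cY_M$ lie above $s$. Let $\cW_M$ be the set of subgroups $Q(W(\fc))$, where $\fc$ runs over the points above $c$ on the component of $Q$. That component is a Galois cover of $\Sbar$, whose group is the image of $\Gamma$ modulo $M$. So $\cW_M$ is one orbit of this group, and each of its elements arises from the same number of points $\fc$. All these points have the same ramification index. Moreover, $\cW_{pq}=\cW_p\times\cW_q$.

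For $p\in\mathcal P$, the space $\cA_s[p]$ is the orthogonal sum of the non-degenerate planes $E[p]$ and $E'[p]$. We call $W\in\cW_p$ \emph{split} if it is stable under $\rho$, that is, if
$$
W=(W\cap E[p])\oplus(W\cap E'[p]).
$$
A Lagrangian plane is split exactly when it meets $E[p]$ non-trivially. Let $\theta_p$ be the proportion of split elements of $\cW_p$. There are three cases.
\begin{itemize}
\item If $G=\Sp_4$ and $\dim T=1$, then $\cW_p$ consists of all lines, and $\theta_p=2/(p^2+1)$.
\item If $G=\Sp_4$ and $\dim T=2$, then $\cW_p$ consists of all Lagrangian planes, and $\theta_p=(p+1)/(p^2+1)$.
\item If $G\ne\Sp_4$, then $\dim T=2$. The set $\cW_p$ consists of the sums $\ell_+\oplus\ell_-$ of lines in the two eigenspaces of $\iota$. Since $p\nmid n'$, the plane $E[p]$ contains no eigenvector of $\iota$. It is therefore the graph of an isomorphism between the eigenspaces, and $\theta_p=1/(p+1)$.
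\end{itemize}
In every case
\begin{equation}\label{variance}
\theta_p(1-\theta_p)\ge X^{-2}.
\end{equation}

\emph{A measure on the places.} We apply Lemmas \ref{runge} and \ref{cover} to all the levels $M$ above and to $M=1$. We replace the radii by their maximum over these levels. This changes the sums in Lemma \ref{runge}(2) by $O(X^{O(1)})$. Let $V$ be the set of places of $K$ at which $s$ lies in the resulting disc around $c$. We give $v\in V$ the mass
$$
\mu(v)=\frac{\deg x}{h(x(s))}\,d_v\log|x(s)|_v ,
$$
where $\deg x$ is the degree of $x$ on $\Sbar$.

Let $V_p$ be the set of $v\in V$ such that $W_{p,w}$ is split for $w\mid v$. This condition does not depend on $w$, because $\rho$ is defined over $K$.

Put $\epsilon=X^{-3}/5$. We use Lemma \ref{runge}(2) with $\epsilon/(2\Lambda\deg x)$ in place of $\epsilon$, and sum over the appropriate points $\fc$ above $c$. We find that either $h\ll X^{O(1)}$, or
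\begin{equation}\label{independent}
|\mu(V)-1|\le\epsilon,\qquad|\mu(V_p)-\theta_p|\le\epsilon,\qquad|\mu(V_p\cap V_q)-\theta_p\theta_q|\le\epsilon
\end{equation}
for all distinct $p,q\in\mathcal P$. In the first case $h\ll(D+\log h)^{O(1)}$, which gives the proposition.

It remains to exclude \eqref{independent}. Consider the $r$ functions $f_p=1_{V_p}-\theta_p$ in $L^2(V,\mu)$. By \eqref{independent}, each entry of their Gram matrix differs by at most $4\epsilon$ from the corresponding entry of the diagonal matrix with entries $\theta_p(1-\theta_p)$. Since $r\le X$, we have $4\epsilon r<X^{-2}$. By \eqref{variance} the Gram matrix is invertible, so the $f_p$ are linearly independent.

On the other hand, by Lemma \ref{stable}, a place in $V$ that does not lie above $\Sigma$ belongs to every $V_p$. So each $f_p$ is constant outside a fixed set of at most $r-2$ places. Such functions form a space of dimension at most $r-1$, which is a contradiction.
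\end{proof}

\section{Families without a common cusp}

In this section $\cA$ is of type (I) or (II) and has no common cusp. We consider $s\in\Xi$, and in type (II) we again assume that $E$ is not a factor.

\begin{lemma}\label{integral}
There are $\ll D$ places $v$ of $K$ with $|j_E|_v>1$ or $|j_{E'}|_v>1$. In type (II) we have moreover $h\ll n^2$.
\end{lemma}

\begin{proof}
In type (I) the curve $S$ is complete, so $\cG$ is an abelian scheme away from finitely many primes. At all other finite places $\cA_s$, $E$ and $E'$ have good reduction.

In type (II), put $J_{i,v}=\log^+|j(\cE_{i,s})|_v$. The two $j$-invariants have no common pole on $\Sbar$. So $\min\{J_{1,v},J_{2,v}\}$ is bounded by a constant, and it is zero unless $v$ lies above a fixed finite set of places of $k$. The curves $E$, $E'$, $\cE_{1,s}$ and $\cE_{2,s}$ are all isogenous, so they have potentially good reduction at the same places. This gives the first claim.

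The projections of $E$ to the two factors have positive degrees, whose sum is $n$. So there is an isogeny $\cE_{1,s}\to\cE_{2,s}$ of degree at most $n^2$. Comparing Tate parameters at finite places, and reduced periods at archimedean places, we get
$$
J_{1,v}\le n^2\min\{J_{1,v},J_{2,v}\}+O(n^2),
$$
where the last term occurs only for archimedean $v$. Summing over $v$ gives $h(j(\cE_{1,s}))\ll n^2$, and hence $h\ll n^2$.
\end{proof}

\begin{lemma}\label{large}
We have $h\ll h(j_E)+\log D$ and $h\ll h(j_{E'})+\log D$.
\end{lemma}

\begin{proof}
Both $E$ and $E'$ are elliptic curves of degree $n$ in $\cA_s$, and $\log n\ll\log(Dh)$. So it is enough to prove
\begin{equation}\label{lower}
h\ll h(j_E)+\log n+1 ,
\end{equation}
by an argument that applies equally to $E'$. In type (II) this is clear, since there is an isogeny $E\to\cE_{1,s}$ of degree at most $n$.

In type (I), we first show that the Hodge bundle $\omega=(\Lie\cA)^\vee$ on the complete curve $S$ is ample. This is the argument behind Fujita's decomposition. The Hodge metric on $\Lie\cA$ has semi-negative curvature \cite{Gri}, so all its subbundles have degree at most $0$. If $\omega$ is not ample, Hartshorne's criterion \cite{Har} gives a non-zero subbundle of $\Lie\cA$ of degree $0$. By the curvature formula, its second fundamental form and the Kodaira--Spencer map on it both vanish. It therefore comes from a unitary local subsystem of the complex homology. Since $\Gamma$ is Zariski dense in $G$, we obtain a non-zero subrepresentation of $\C^4$ which is unitary for $G(\R)$. But $G(\R)$ is $\Sp_4(\R)$, $\SL_2(\R)^2$ or $\SL_2(\R)$, and it acts by a sum of standard representations. This is impossible, so $\omega$ is ample.

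It follows that $\mathcal O(1)$ is ample on the surface of lines in $\Lie\cA$. Hence $h$ is bounded by a multiple of the $\mathcal O(1)$-height of the point $(s,\Lie E)$, plus a constant. We compute this height with the integral structure $\Lie\cG$ and the metric given by $L$. It equals $-\widehat{\deg}\,\mathcal N$, where $\mathcal N=\Lie E\cap\Lie\cG_s$ and the degree is normalized by $[K:\Q]$.

The Lie algebra of the N\'eron model of $E$ is contained in $\mathcal N$. The Hermitian form of $L$ on $\Lie E$ is $n$ times that of the principal polarization of $E$. As $E$ is semistable over $K$, we get
$$
-\widehat{\deg}\,\mathcal N\le h_F(E)+\tfrac12\log n+O(1).
$$
This proves \eqref{lower}.
\end{proof}

\begin{proposition}\label{complete}
Under the hypotheses of this section, $\Delta(s)\ll D^{O(1)}$.
\end{proposition}

\begin{proof}
By \eqref{complexity}, we may assume that $h$ is larger than any fixed multiple of $\log D$. Lemma \ref{large} then gives $h(j_E)\gg h$ and $h(j_{E'})\gg h$. By Lemma \ref{integral}, we can apply Lemma \ref{lang}(2) to both curves with $\nu\ll D$.

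We apply it first to the image of $P(s)$ in $\cA_s/E\cong E'$, which is a torsion point of order $m$. The second alternative would give $h\ll\log D$. Hence $m\ll D$.

We apply it next to the non-torsion point $mP(s)\in E(K)$. Together with \eqref{small}, it gives
$$
h\ll h(j_E)\ll D^3\,\frac{m^2h}{n}+\log D\ll\frac{D^5h}{n}+\log D .
$$
Hence $n\ll D^5$.

In type (II), Lemma \ref{integral} now gives $h\ll D^{10}$, and we conclude by \eqref{complexity}. In type (I) we have $\|u\|\le n$, and $I(s)\ll1$ because there are no cusps. So $\Delta(s)\ll D^6$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We claim that
\begin{equation}\label{orbit}
\Delta(s)\ll D(s)^{O(1)}\qquad\text{for all }s\in\Xi .
\end{equation}
By \eqref{complexity}, this holds whenever $h\ll D^{O(1)}$.

In type (III), either $\cE_{1,s}$ has complex multiplication, or it is isogenous to the constant curve $\cE_2$. In the first case its discriminant $\Delta_0$ satisfies $|\Delta_0|\ll D^3$, and $h\ll|\Delta_0|^{1/2}$ as in \cite{Bar}. In the second case we apply the isogeny estimate \cite[Th\'eor\`eme 1.4]{GR} starting from $\cE_2$. It gives an isogeny of degree $\ll D^{O(1)}$, so $h\ll\log D$.

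In type (II), suppose that $E$ is one of the factors. Then the other coordinate of $P$ becomes torsion at $s$. That coordinate is a non-torsion section of a non-isotrivial elliptic scheme, so $h\ll1$ by Silverman's specialization theorem \cite{Sil83}.

All the remaining points are covered by Proposition \ref{degenerate} if there is a common cusp, and by Proposition \ref{complete} if there is none. This proves \eqref{orbit}.

We now apply Proposition \ref{count} with $\epsilon$ small in terms of the exponent in \eqref{orbit}. It follows that $D(s)$ is bounded on $\Xi$, and then so is $\Delta(s)$. Thus every $s\in\Xi$ has a non-generic endomorphism of bounded norm. By \eqref{finite} the set $\Xi$ is finite, and the theorem is proved. \qed

\end{document}
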